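# A smooth flow on Hilbert space with a compact global attractor and no equilibrium or periodic orbit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a globally Lipschitz $C^\infty$ vector field on separable Hilbert space whose flow has a compact global attractor but no equilibrium and no periodic orbit. Its time-one map disproves Nussbaum's 1972 conjecture that a continuous self-map of a closed convex set with a compact attractor has a fixed point. We deduce that the conjecture holds on a given closed convex set exactly when that set is locally compact. We also show that no decay rate for the measure of noncompactness of the iterates forces a fixed point, and we realize the example as a nonlocal parabolic equation on $\mathbb R^d$. Compactness comes from tail estimates for the translation operator.

## 1. Introduction

### The problem

Let $C$ be a closed convex subset of a Banach space and let $f:C\to C$ be continuous. A set $A$ *attracts* a set $D$ if $\sup_{x\in D}\operatorname{dist}(f^n(x),A)\to0$. An *attractor for compact sets* is a nonempty compact set $A\subset C$ with $f(A)\subset A$ that attracts every compact subset of $C$. A *global attractor* is a compact set with $f(A)=A$ that attracts every bounded set. The same terms apply to semiflows.

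**Conjecture** (Nussbaum [14]; see also [9]). *If $f:C\to C$ is continuous and has an attractor for compact sets, then $f$ has a fixed point.*

When $f$ is the operator of translation along trajectories of a $T$-periodic evolution equation, this asks whether a compact attractor forces a $T$-periodic solution. The autonomous version asks whether a compact global attractor must contain an equilibrium.

### Previous results

A fixed point is known to exist under each of the following additional hypotheses:

* $f$ is compact (Browder [1], Horn [8]);
* $f$ is a strict set-contraction, or is condensing (Nussbaum [14], Hale and Lopes [7]);
* the iterates of $f$ are equicontinuous (Janos and Solomon [9], extended by Ko and Tan [11]);
* $C$ is bounded and some iterate of $f$ is compact (Cauty [2]).

Cauty's theorem settled the closely related conjecture on compact iterates. Further index-theoretic results are due to Mallet-Paret and Nussbaum [13], and Steinlein [15] surveys the subject. Recently Temur [16] disproved Horn's coincidence conjecture, which also arose in this theory. His example concerns two commuting maps of a compact convex set and does not decide the conjecture above. To my knowledge, that conjecture has remained open.

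### New results

**Theorem A.** *Let $H$ be a separable infinite-dimensional real Hilbert space. There is a $C^\infty$ vector field $v:H\to H$, each of whose derivatives of order at least one is bounded on $H$, whose flow $\Phi_t$ has the following properties.*

1. *The ball $B=\{\|u\|\le4\}$ is positively invariant.*
2. *The flow has a compact global attractor $A\subset B$.*
3. *$\Phi_T(u)\ne u$ for every $u\in H$ and every $T>0$.*

Thus $\Phi_1$ is a counterexample to the conjecture, both on $H$ and on $B$. The conjecture therefore fails even if the map is a bi-Lipschitz $C^\infty$ diffeomorphism, all bounded sets are attracted, and one asks only for a periodic point.

The next result is an analogue of Klee's theorem [10] that a closed convex set has the fixed point property only if it is compact.

**Theorem B.** *The conjecture holds on a nonempty closed convex subset $C$ of a Banach space if and only if $C$ is locally compact. If $C$ is not locally compact, some continuous $f:C\to C$ without periodic points has a compact invariant set attracting all of $C$.*

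Let $\beta$ be the Hausdorff measure of noncompactness. Cauty's hypothesis says that $\beta(f^n(C))=0$ for some $n$. It cannot be relaxed to any rate of decay.

**Theorem C.** *For every sequence $\varepsilon_n>0$ there is a continuous self-map $f$ of a closed ball $C\subset\ell^2$ that has a global attractor, has no periodic point, and satisfies $\beta(f^n(C))\le\varepsilon_n$ for all $n\ge1$.*

**Theorem D.** *For every $d\ge1$ there is a $C^\infty$ map $F:L^2(\mathbb R^d)\to H^1(\mathbb R^d)$, bounded together with each of its derivatives, such that*
$$u_t=\Delta u-u+F(u)\tag{1}$$
*has a compact global attractor in $H^1(\mathbb R^d)$ but has no stationary or time-periodic solution.*

The map $F$ is nonlocal. On a bounded domain with Dirichlet conditions there is no such example, by Schauder's theorem applied to $(1-\Delta)^{-1}F$.

### Method

Ćwiszewski and Łukasiak [3], following Wang [17], recover compactness of the translation operator on $\mathbb R^d$ from tail estimates of the form
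$$\int_{|x|\ge n}|u(t)|^2\,dx\le R^2e^{-2\nu t}+\alpha_n,\qquad \alpha_n\to0.$$
With a similar estimate for differences of solutions, the operator becomes ultimately compact. It then has a fixed point index, which yields periodic solutions.

We use tail estimates of the same shape, but let the rate $\nu$ tend to zero as $n\to\infty$; see (7). This is still enough to obtain a compact attractor, but it no longer forces a fixed point.

The system is an infinite chain of cells, each smaller and slower than the one before. A cell contains two "clocks", at least one of which is always running, so it is never at rest. A clock left running may leave every compact set. The next cell prevents this by sending a signal that makes the two clocks take turns, and the idle clock is reset. Since there is no last cell, every clock is reset regularly.

Throughout, a map is *boundedly smooth* if it is $C^\infty$ and it and each of its derivatives are bounded on bounded sets. We write $s_+=\max(s,0)$ and $[s]=\min(1,s_+)$.

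## 2. A clock

Let $E=\ell^2(\{0,1,2,\dots\})$, with basis $(e_j)$ and norm $|\cdot|$. We also use the norms $|\cdot|_1$ and $|\cdot|_\infty$.

**Lemma 1.** *There are $c,\eta\in(0,\frac12)$ and a boundedly smooth map $G:E\to E$ such that, for all $h\in E$:*

* **(G1)** $|G(h)|\le1$;
* **(G2)** $|G(h)-h|_\infty\ge c$;
* **(G3)** *if $n\ge0$ and $|h_j|\le\eta$ for all $j\ge n$, then $G(h)_j=0$ for all $j\ge n+1$.*

Steps 1 and 2 below are a version of the construction of Lin and Sternfeld [12]. Step 3 makes the map smooth.

*Proof.* **Step 1: a map of a cone.** Put $\gamma(j+s)=(1-s)e_j+se_{j+1}$ for integers $j\ge0$ and $0\le s\le1$. Let
$$\Gamma=\{r\gamma(x):r,x\ge0\}.$$
This is the set of nonnegative sequences supported in two adjacent indices. A difference of two elements of $\Gamma$ has at most four nonzero coordinates.

We have $|\gamma(x)-\gamma(x')|_1\ge\min(1,|x-x'|)$, as one checks for $x,x'$ in equal, adjacent and nonadjacent unit intervals. Hence $D=|r\gamma(x)-r'\gamma(x')|_1$ satisfies
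$$|r-r'|\le D,\qquad r\min(1,|x-x'|)\le D+|r-r'|\le 2D.\tag{2}$$

Define $g(r\gamma(x))=R\,\gamma(X)$, where
$$R=\max\big\{[2-x],\,[\,|4r-2|\,]\big\},\qquad
X=\begin{cases}0,&r\le\frac12,\\ \big(x-2+3[4r-3]\big)_+,&r>\frac12.\end{cases}$$
For $r\le\frac14$ the value is $e_0$, so $g:\Gamma\to\Gamma$ is well defined at the origin. Note that $X\le x+1$.

At $r=\frac12$ the two formulas give the same value of $R\gamma(X)$: both give $X=0$ if $x\le2$, and $R=0$ if $x\ge2$. So $R\gamma(X)$ is a bounded Lipschitz function of $(r,x)$. Its increments are therefore at most a constant times $|r-r'|+\min(1,|x-x'|)$, and they vanish when $r,r'\le\frac14$. By (2), $g$ is Lipschitz on $\Gamma$.

Let $h=r\gamma(x)$ and $D=|g(h)-h|_1$. We apply (2) in three cases.

* If $R<1$, then $x>1$ and $\frac14<r<\frac34$. Thus $X\le x-1$, and $D\ge\frac18$.
* If $R=1$ and $r\le\frac{23}{24}$, then $D\ge\frac1{24}$.
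* If $r>\frac{23}{24}$, then $X\ge x+\frac12$, and $D\ge r/4$.

In every case $|g(h)-h|_\infty\ge\frac1{96}$.

**Step 2: extension to $E$.** Let $\delta(h)$ be the distance from $h$ to $\Gamma$ in $|\cdot|_\infty$, and put
$$\pi(h)_j=(h_j-\delta(h))_+ .$$
If $|i-j|\ge2$, every element of $\Gamma$ vanishes at $i$ or at $j$, so $\delta(h)\ge\min(h_i,h_j)$. Thus $\pi(h)\in\Gamma$. The map $\pi$ is the identity on $\Gamma$ and is $2$-Lipschitz for $|\cdot|_\infty$.

Set $G_0=g\circ\pi$. Then $|G_0|\le1$, and for some $L\ge1$,
$$|G_0(h)-G_0(h')|\le L|h-h'|_\infty .$$
Since $\pi(G_0(h))=G_0(h)$, Step 1 gives
$$\tfrac1{96}\le|G_0(h)-\pi(h)|_\infty\le2|G_0(h)-h|_\infty .$$
If $h_j=0$ for all $j\ge n$, then either $\pi(h)=0$ or $\pi(h)=r\gamma(x)$ with $x\le n-1$. In both cases $G_0(h)_j=0$ for $j\ge n+1$.

**Step 3: smoothing.** Let $\eta=1/(1200L)$ and $\theta(s)=\operatorname{sign}(s)(|s|-2\eta)_+$. Let $\kappa$ be a smooth probability density supported in $[-\eta,\eta]$. Given $h$, choose a finite set $\Lambda\supset\{j:|h_j|>\eta\}$ and put
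$$G(h)=\int_{\mathbb R^\Lambda}G_0\Big(\sum_{j\in\Lambda}\theta(s_j)e_j\Big)\prod_{j\in\Lambda}\kappa(s_j-h_j)\,ds .$$
If $|h_j|\le\eta$, then $\theta(s_j)=0$ wherever $\kappa(s_j-h_j)\ne0$. Hence $G(h)$ does not depend on $\Lambda$, and (G3) holds. Property (G1) is clear.

On the support of the integrand, the argument of $G_0$ is within $3\eta$ of $h$ in $|\cdot|_\infty$. Thus $|G(h)-G_0(h)|\le3L\eta=\frac1{400}$, and (G2) holds with $c=\frac1{400}$.

Finally, let $|h^0|\le\rho$. On the ball $|h-h^0|<\eta/2$ we may use the fixed set $\Lambda=\{j:|h^0_j|>\eta/2\}$, which has at most $4\rho^2/\eta^2$ elements. There $G$ is the convolution, in these variables, of a function bounded by $1$ with a smooth product kernel. So $G$ is smooth, and its $m$-th derivative at $h^0$ is bounded in terms of $m$ and $\rho$. ∎

## 3. A cell

Let $Z=E\times E\times\mathbb R$, with Hilbert norm $|\cdot|$. Write $z=(p,q,y)$ and $w=(p,q)$. The index $i$ ranges over the coordinates of $E\times E$.

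Fix a smooth $a:\mathbb R\to[0,1]$ with $a=0$ on $(-\infty,\frac14]$ and $a=1$ on $[\frac12,\infty)$. Put
$$W(z)=\big(a(y)G(p),\,a(1-y)G(q)\big),\qquad V(z)=W(z)-w .$$
These maps are boundedly smooth, and $|W|\le\sqrt2$. At least one of $a(y)$ and $a(1-y)$ equals $1$, so (G2) gives
$$|V(z)|_\infty\ge c\quad\text{for all }z\in Z.\tag{3}$$

A *cell trajectory* is a solution $z:[t_0,\infty)\to Z$ of
$$w'=V(z),\qquad y'=-y+\sigma(t)\tag{4}$$
with $|z(t)|\le2$ for all $t\ge t_0$. Here the *input* $\sigma:[t_0,\infty)\to[0,1]$ is any continuous function. Along a cell trajectory, $|V(z)|\le|z'|\le2+\sqrt3<4$.

We first show that a cell produces an oscillating signal, whatever its input is.

**Lemma 2.** *There are $\ell,\tau\in(0,1]$ and a boundedly smooth $O:Z\to[0,1]$ such that, for every cell trajectory and every closed interval $I\subset[t_0,\infty)$ of length $\ell$:*

1. *some coordinate $w_i$ is strictly monotone on $I$;*
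2. *$I$ contains an interval of length $\tau$ on which $O(z(t))=0$, and one on which $O(z(t))=1$.*

*Proof.* The map $V$ is Lipschitz on $\{|z|\le2\}$, and $|z'|\le4$. So there is $\ell\in(0,1]$, independent of the trajectory, such that
$$|V(z(t))-V(z(t'))|\le c/4\quad\text{whenever }|t-t'|\le\ell .$$
By (3), some index $i_0$ has $|w_{i_0}'|\ge3c/4$ throughout $I$. This proves assertion 1.

Choose an integer $M\ge(256/c^2)(16/c+2)$ and set
$$P=\frac{c\ell}4,\qquad\epsilon=\frac{c\ell}{16M},\qquad\tau=\frac\epsilon4 .$$
Note that $2\epsilon<P$. Choose smooth functions $\chi,b:\mathbb R\to[0,1]$ such that:

* $\chi(s)=0$ for $|s|\le c/2$, and $\chi(s)=1$ for $|s|\ge3c/4$;
* $b$ is $P$-periodic, equals $1$ within distance $\epsilon/2$ of $P\mathbb Z$, and vanishes at distance at least $\epsilon$ from $P\mathbb Z$.

Define
$$S(z)=\sum_i\chi(V_i(z))\,b(w_i),\qquad O=a\circ S .$$
Near a point $z^0$ with $|z^0|\le\rho$, only indices with $|V_i(z^0)|>c/4$ contribute. There are at most $16(\rho+2)^2/c^2$ of them. The derivatives of each term are bounded on bounded sets, uniformly in $i$. Hence $S$ and $O$ are boundedly smooth.

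*An interval with $O=1$.* During $I$, the coordinate $w_{i_0}$ travels monotonically a distance of at least $3P$. It therefore crosses a whole interval of length $\epsilon$ on which $b=1$. Its speed is at most $4$, so the crossing takes time at least $\tau$. During the crossing $S\ge1$, and so $O=1$.

*An interval with $O=0$.* Call $i$ *active* if $|V_i(z(t))|>c/2$ for some $t\in I$. Only active indices contribute to $S$ on $I$. An active coordinate is monotone on $I$, with speed between $c/4$ and $4$. Since $|V|\le4$, there are at most $256/c^2$ active indices.

Each active coordinate meets at most $4\ell/P+2=16/c+2$ of the intervals $[nP-\epsilon,nP+\epsilon]$. It stays in each for a time interval of length at most $8\epsilon/c=\ell/(2M)$. Thus $S(z(t))$ vanishes on $I$ outside at most $M$ intervals of total length at most $\ell/2$. One of the remaining intervals has length at least $\ell/(2M+2)\ge\tau$. ∎

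Fix, once and for all, $K\ge2$ such that
$$3e^{-K\tau/2}\le\eta/2 .$$
Put $J=\lceil2K/\eta\rceil+1$ and define the finite-dimensional subspace
$$Z_0=\{(p,q,y)\in Z: p_j=q_j=0\text{ for all }j\ge J\}.$$

**Lemma 3 (tail estimate inside a cell).** *Let $z$ be a cell trajectory. Suppose every closed interval of length $K$ in $[t_0,\infty)$ contains an interval of length $K\tau$ on which $\sigma=0$, and one on which $\sigma=1$. Then*
$$\operatorname{dist}(z(t),Z_0)\le2e^{-(t-t_0-K)}\qquad(t\ge t_0+K).$$

*Proof.* Fix $t\ge t_0+K$, and take an interval of length $K\tau$ in $[t-K,t]$ on which $\sigma=0$. There $y'=-y$, so on its second half $|y|\le2e^{-K\tau/2}\le\frac14$. On that half $a(y)=0$ and $p'=-p$. At its right endpoint $s$ we therefore have
$$|p(s)|\le2e^{-K\tau/2}\le\eta/2 .$$

We claim that, for every $n\ge0$,
$$|p_j|\le\eta\ \text{ on }\ [s,\,s+(n+1)\eta/2]\quad\text{for all }j\ge n.\tag{5}$$
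Each coordinate satisfies $p_j'=-p_j+a(y)G(p)_j$, and the forcing term has modulus at most $1$. So $|p_j|$ grows by at most $\eta/2$ in time $\eta/2$. This proves (5) for $n=0$.

Suppose (5) holds for $n$. By (G3), the coordinates with $j\ge n+1$ are unforced on that interval, so they remain at most $\eta/2$ in modulus. They then remain at most $\eta$ for a further time $\eta/2$. This proves (5) for $n+1$.

Take $n=J-1$. Since $t-s\le K$, (5) and (G3) give $G(p(t))_j=0$ for all $j\ge J$.

The same argument applies to $q$, using an interval on which $\sigma=1$. On its second half, $|1-y|\le3e^{-K\tau/2}\le\frac14$.

Hence $p_j'=-p_j$ and $q_j'=-q_j$ for all $j\ge J$ at all times $t\ge t_0+K$. The estimate follows. ∎

## 4. Proof of Theorem A

### The vector field

Identify $H$ with the Hilbert sum $\bigoplus_{k\ge1}Z$, with elements $u=(u_k)$ and norm $\|\cdot\|$. Let $\iota_k:Z\to H$ be the $k$-th inclusion. Let $Q_n$ be the orthogonal projection onto the components $k\ge n$.

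Choose smooth $\zeta,\psi:\mathbb R\to[0,1]$ such that

* $\zeta=1$ on $(-\infty,4]$ and $\zeta=0$ on $[5,\infty)$;
* $\psi=0$ on $(-\infty,9]$ and $\psi=1$ on $[16,\infty)$.

Define $N:Z\times Z\to Z$ by
$$N(z,\tilde z)=\big(\zeta(|z|^2)W(z),\ \zeta(|\tilde z|^2)O(\tilde z)\big).$$
Then $|N|\le\sqrt3$, and every derivative of $N$ is globally bounded. Set
$$v(u)=\sum_{k\ge1}K^{-k}\Big\{\iota_k\Big(-u_k+\tfrac1kN\big(ku_k,(k+1)u_{k+1}\big)\Big)-\psi\big(k\|Q_ku\|^2\big)Q_ku\Big\}.$$

The last term in braces is $k^{-1/2}\Psi(k^{1/2}Q_ku)$, where $\Psi(x)=\psi(\|x\|^2)x$ has bounded derivatives of every positive order. So for $m\ge1$, the $m$-th derivative of the expression in braces is bounded on $H$ by $C_m(k+1)^m$. Its value at $0$ has norm at most $\sqrt3$.

Because of the factor $K^{-k}$, the series converges uniformly on bounded sets, and each differentiated series converges uniformly on $H$. Thus $v$ has the stated regularity. In particular it is globally Lipschitz and generates a flow $\Phi_t$ of bi-Lipschitz $C^\infty$ diffeomorphisms.

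In components, the equation $u'=v(u)$ reads
$$u_k'=-\big(K^{-k}+D_k(u)\big)u_k+\frac{K^{-k}}kN\big(ku_k,(k+1)u_{k+1}\big),$$
where
$$D_k(u)=\sum_{n\le k}K^{-n}\psi\big(n\|Q_nu\|^2\big)\ge0 .$$

We will use the bound $\sum_{k\ge n}k^{-2}\le2/n$. For $\|u\|\ge4$ we have $D_k(u)\ge K^{-1}$ for all $k$, so Cauchy–Schwarz gives
$$\langle v(u),u\rangle\le K^{-1}\big(\sqrt6\,\|u\|-\|u\|^2\big)\le-\frac{\|u\|^2}{4K}.\tag{6}$$
This proves assertion 1.

### The tail of the chain

**Lemma 4 (tail estimate along the chain).** *Every solution with $\|u(0)\|\le\rho$ can be written, for $t\ge0$, as $u(t)=\xi(t)+\omega(t)$, where for all $k,n\ge1$*
$$|\omega_k(t)|\le\frac{\sqrt3}k,\qquad\|Q_n\omega(t)\|^2\le\frac6n,$$
$$\|\xi(t)\|^2\le\rho^2e^{-2K^{-n}t}+\frac{49}n.\tag{7}$$
*In particular, $\|\xi(t)\|\to0$ as $t\to\infty$, uniformly for $\|u(0)\|\le\rho$.*

*Proof.* Put
$$\xi_k(t)=\exp\Big(-\int_0^t\big(K^{-k}+D_k(u(s))\big)\,ds\Big)u_k(0),\qquad\omega=u-\xi .$$
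Variation of constants and $D_k\ge0$ give
$$|\omega_k(t)|\le\int_0^te^{-K^{-k}(t-s)}K^{-k}\frac{\sqrt3}k\,ds\le\frac{\sqrt3}k .$$
The bound on $Q_n\omega$ follows by summing.

Fix $n$ and $t$. For $k<n$ we have
$$|\xi_k(t)|\le e^{-K^{-n}t}|u_k(0)|.\tag{8}$$
This proves (7) when $\|Q_n\xi(t)\|\le7/\sqrt n$.

Otherwise $\|Q_n\xi(s)\|>7/\sqrt n$ for all $s\in[0,t]$, because each $|\xi_k|$ is nonincreasing. Then
$$\sqrt n\,\|Q_nu(s)\|>7-\sqrt6>4\qquad(0\le s\le t),$$
so $D_k(u(s))\ge K^{-n}$ for all $k\ge n$. Hence (8) holds for every $k$, and (7) follows again.

For the last assertion, let $t\to\infty$ and then $n\to\infty$ in (7). ∎

### Each component eventually behaves as a cell

Fix $\rho$ and $k$. By Lemma 4, there is a time $t_k=t_k(\rho)$ such that $(k+1)\|\xi(t)\|\le\frac14$ whenever $t\ge t_k$ and $\|u(0)\|\le\rho$. For such $t$ and all $n\le k+1$,
$$n|u_n(t)|\le\sqrt3+\tfrac14<2,\qquad\sqrt n\,\|Q_nu(t)\|\le\sqrt6+\tfrac14<3.\tag{9}$$
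In particular, $D_k(u(t))=D_{k+1}(u(t))=0$.

Put $z_n(s)=n\,u_n(K^ns)$. For $n\in\{k,k+1\}$ and $s\ge K^{-n}t_k$, the component equation becomes
$$z_n'(s)=-z_n(s)+N\big(z_n(s),z_{n+1}(s/K)\big),\qquad|z_n(s)|\le2 .$$
Thus $z_k$ and $z_{k+1}$ are cell trajectories, and the input of $z_k$ is
$$\sigma(s)=O\big(z_{k+1}(s/K)\big).$$
Lemma 2 applies to $z_{k+1}$ whatever its own input is. Since $\ell\le1$, it shows that $\sigma$ satisfies the hypothesis of Lemma 3. Therefore
$$\operatorname{dist}\big(ku_k(t),Z_0\big)\le2\exp\big(K-K^{-k}(t-t_k)\big)\qquad(t\ge t_k+K^{k+1}).\tag{10}$$

### The attractor

Let
$$\mathcal K=\{u\in H:u_k\in Z_0\text{ and }|u_k|\le2/k\text{ for all }k\}.$$
This set is compact, because $Z_0$ is finite-dimensional and $\sum k^{-2}<\infty$.

Fix $n$. Form $\tilde u(t)$ from $u(t)$ by projecting the components $k<n$ orthogonally onto $Z_0$ and replacing the others by zero. By (9), $\tilde u(t)\in\mathcal K$ for $t\ge t_n$. Use (10) for the components $k<n$, and Lemma 4 for the rest. This gives
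$$\limsup_{t\to\infty}\ \sup_{\|u(0)\|\le\rho}\operatorname{dist}(u(t),\mathcal K)^2\le\frac6n .$$
Since $n$ is arbitrary, $\mathcal K$ attracts every bounded set.

The set $\mathcal K$ lies in the ball of radius $\sqrt8<4$, so $B$ absorbs every bounded set. Moreover, every sequence $\Phi_{s_i}(u^i)$ with $u^i\in B$ and $s_i\to\infty$ has a subsequence converging to a point of $\mathcal K$. A continuous semiflow with a bounded absorbing set and this compactness property has a global attractor, namely the set of all such limits (see [6]). This proves assertion 2, with $A\subset\mathcal K$.

### No equilibria or periodic orbits

Suppose $\Phi_T(u)=u$ with $T>0$. Choose $k$ with $K^k\ell>T$. We showed above that $z_k$ is eventually a cell trajectory. By Lemma 2, some coordinate of $u_k(t)$ is strictly monotone on a time interval of length $K^k\ell$. This is impossible for a $T$-periodic function. Assertion 3 follows, and Theorem A is proved. ∎

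## 5. Proofs of Theorems B, C and D

We use a standard transfer argument, as in [10]. Suppose $e:B\to C$ is a homeomorphism onto a closed subset of a metric space $C$. By Dugundji's theorem [5], a continuous map from a closed subset of a metric space into a convex subset of a normed space extends continuously to the whole space, with values in that convex set. So $e^{-1}$ extends to a continuous map $r:C\to B$. Put
$$f=e\circ\Phi_1\circ r,\qquad\text{so that}\qquad f^n=e\circ\Phi_n\circ r.\tag{11}$$
A periodic point of $f$ would lie in $e(B)$ and give one of $\Phi_1$, so there is none. The set $e(A)$ is compact and invariant. Each of its neighbourhoods contains $f^n(C)=e(\Phi_n(B))$ for large $n$. Thus $e(A)$ attracts all of $C$.

### Proof of Theorem B

A closed convex set is locally compact exactly when its closed bounded subsets are compact. Indeed, a homothety centred at a point of the set maps any bounded subset into a given neighbourhood of that point.

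Suppose $C$ is not locally compact. Take a bounded sequence in $C$ with no convergent subsequence, and let $C_0$ be its closed convex hull. Then $C_0$ is separable and not locally compact. By the theorem of Dobrowolski and Toruńczyk [4], every separable closed convex subset of a Banach space that is not locally compact is homeomorphic to $\ell^2$. This applies to both $B$ and $C_0$. So there is a homeomorphism $e:B\to C_0$, and (11) gives the required map.

The converse is classical. Horn's theorem [8] concerns convex sets $S_0\subset S_1\subset S_2$ in a Banach space, with $S_0,S_2$ compact and $S_1$ open in $S_2$. It gives a fixed point of a continuous map $f$ provided that, for some $m\ge1$,
$$f^j(S_1)\subset S_2\quad(1\le j<m),\qquad f^j(S_1)\subset S_0\quad(m\le j<2m).$$
Let $C$ be locally compact. Take for $S_0$ the intersection of $C$ with a closed ball whose interior contains the attractor, and for $S_1$ its intersection with a larger open ball. Since $\overline{S_1}$ is compact, there is $m$ with $f^j(S_1)\subset S_0$ for all $j\ge m$. Take for $S_2$ the intersection of $C$ with a closed ball containing $f^j(\overline{S_1})$ for $0\le j<m$. Horn's theorem now applies. ∎

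### Proof of Theorem C

Let $\delta_n=\sup_{u\in B}\operatorname{dist}(\Phi_n(u),A)$, so that $\delta_n\to0$. The numbers
$$c_m=\min\big(\{1\}\cup\{\varepsilon_n/5:\delta_n>1/m\}\big)$$
are positive, since each is the minimum of a finite set. Put
$$\varphi(s)=\sum_{m\ge1}2^{-m}c_m\,[s-1/m].$$
This function is bounded, continuous and nondecreasing on $[0,\infty)$. It vanishes only at $0$, and $\varphi(\delta_n)\le\varepsilon_n/5$.

Let $\lambda(u)=\varphi(\operatorname{dist}(u,A))$, and let $U:H\to H$ be an injective compact linear operator. Define
$$e:B\to H\times H\times\mathbb R,\qquad e(u)=\big(Uu,\ \lambda(u)u,\ \lambda(u)\big).$$
This map is continuous, injective and bounded.

Suppose $e(u^i)$ converges. If $\lim\lambda(u^i)>0$, then $u^i$ converges. Otherwise $\operatorname{dist}(u^i,A)\to0$, and a subsequence converges because $A$ is compact. So $e$ is proper, and is therefore a homeomorphism onto a closed set.

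Let $C$ be a closed ball containing $e(B)$, and define $f$ by (11). Every point of $f^n(C)=e(\Phi_n(B))$ lies within $\sqrt{17}\,\varphi(\delta_n)\le\varepsilon_n$ of the compact set $\overline{U(B)}\times\{0\}\times\{0\}$. Hence $\beta(f^n(C))\le\varepsilon_n$. ∎

### Proof of Theorem D

Take for $H$ the space of real functions in $L^2(\mathbb R^d)$ whose Fourier transform is supported in the closed unit ball, with the $L^2$ norm. It is separable and infinite-dimensional. The orthogonal projection $\Pi$ onto $H$ commutes with $\Delta$. On $H$, the operator $\Delta$ is bounded and the $L^2$ and $H^1$ norms are equivalent.

Let $v$ be the vector field of Theorem A on this space. Choose a smooth $\mu:\mathbb R\to[0,1]$ with $\mu=1$ on $(-\infty,25]$ and $\mu=0$ on $[36,\infty)$. Put
$$F(u)=\mu(\|\Pi u\|^2)\big(v(\Pi u)+(1-\Delta)\Pi u\big).$$
Then $F$ has the stated regularity, and (1) splits into two independent equations.

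The component $(1-\Pi)u$ solves the linear equation with generator $\Delta-1$, so its $H^1$ norm decays at least as fast as $e^{-t}$. The component $h=\Pi u$ solves
$$h'=\mu(\|h\|^2)\,v(h)+\big(1-\mu(\|h\|^2)\big)(\Delta-1)h .$$
By (6), $\langle h',h\rangle\le-\|h\|^2/(4K)$ whenever $\|h\|\ge4$. So $h$ enters $B$ in a time that is uniform for bounded initial data, and from then on it follows the flow $\Phi_t$.

Hence $A$ is the global attractor of (1) in $H^1(\mathbb R^d)$. A stationary or periodic solution would lie in $A$, and would contradict assertion 3 of Theorem A. ∎

**Remark.** Since $A$ is compact in $L^2$, the solutions of (1) satisfy, for every $\rho$,
$$\lim_{n\to\infty}\ \limsup_{t\to\infty}\ \sup_{\|u(0)\|_{H^1}\le\rho}\int_{|x|\ge n}|u(t)|^2\,dx=0 .$$
So dissipativity and asymptotically small tails do not by themselves produce periodic solutions. The quantitative tail estimates in [3] cannot be replaced by this qualitative property.

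## References

1. F. E. Browder, On a generalization of the Schauder fixed point theorem, *Duke Math. J.* 26 (1959), 291–303.
2. R. Cauty, Un théorème de Lefschetz–Hopf pour les fonctions à itérées compactes, *J. Reine Angew. Math.* 729 (2017), 1–27.
3. A. Ćwiszewski and R. Łukasiak, A Landesman–Lazer type result for periodic parabolic problems on $\mathbb R^N$ at resonance, arXiv:1410.3400.
4. T. Dobrowolski and H. Toruńczyk, Separable complete ANR's admitting a group structure are Hilbert manifolds, *Topology Appl.* 12 (1981), 229–235.
5. J. Dugundji, An extension of Tietze's theorem, *Pacific J. Math.* 1 (1951), 353–367.
6. J. K. Hale, *Asymptotic Behavior of Dissipative Systems*, Math. Surveys Monogr. 25, Amer. Math. Soc., 1988.
7. J. K. Hale and O. Lopes, Fixed point theorems and dissipative processes, *J. Differential Equations* 13 (1973), 391–402.
8. W. A. Horn, Some fixed point theorems for compact maps and flows in Banach spaces, *Trans. Amer. Math. Soc.* 149 (1970), 391–404.
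9. L. Janos and J. L. Solomon, A fixed point theorem and attractors, *Proc. Amer. Math. Soc.* 71 (1978), 257–262.
10. V. L. Klee, Some topological properties of convex sets, *Trans. Amer. Math. Soc.* 78 (1955), 30–45.
11. H.-M. Ko and K.-K. Tan, Attractors and a fixed point theorem in locally convex space, *Comment. Math. Univ. Carolin.* 21 (1980), 71–79.
12. P. K. Lin and Y. Sternfeld, Convex sets with the Lipschitz fixed point property are compact, *Proc. Amer. Math. Soc.* 93 (1985), 633–639.
13. J. Mallet-Paret and R. D. Nussbaum, Asymptotic fixed point theory and the beer barrel theorem, *J. Fixed Point Theory Appl.* 4 (2008), 203–245.
14. R. D. Nussbaum, Some asymptotic fixed point theorems, *Trans. Amer. Math. Soc.* 171 (1972), 349–375.
15. H. Steinlein, 70 years of asymptotic fixed point theory, *J. Fixed Point Theory Appl.* 17 (2015), 3–21.
16. F. Temur, A counterexample to Horn's coincidence conjecture, arXiv:2609.06247.
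17. B. Wang, Attractors for reaction-diffusion equations in unbounded domains, *Physica D* 128 (1999), 41–52.
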